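\documentclass[11pt,leqno]{article}
\usepackage{amssymb,amsthm,amsmath,mathrsfs,fullpage}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theo]{Remark}
\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\SL}{SL}\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\Spin}{Spin}\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Ind}{Ind}\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Frob}{Frob}
\newcommand{\bA}{\mathbb A}\newcommand{\bC}{\mathbb C}\newcommand{\bF}{\mathbb F}\newcommand{\bG}{\mathbb G}
\newcommand{\bQ}{\mathbb Q}\newcommand{\bR}{\mathbb R}\newcommand{\bT}{\mathbb T}\newcommand{\bZ}{\mathbb Z}
\newcommand{\cD}{\mathcal D}\newcommand{\cH}{\mathcal H}\newcommand{\cL}{\mathcal L}\newcommand{\cN}{\mathcal N}
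\newcommand{\cO}{\mathcal O}\newcommand{\cP}{\mathcal P}\newcommand{\cR}{\mathcal R}\newcommand{\cW}{\mathcal W}
\newcommand{\cX}{\mathcal X}\newcommand{\sE}{\mathscr E}\newcommand{\sL}{\mathscr L}
\newcommand{\fG}{\mathfrak G}\newcommand{\fp}{\mathfrak p}\newcommand{\fq}{\mathfrak q}
\newcommand{\Zb}{\overline{\bZ}_p}\newcommand{\Qb}{\overline{\bQ}_p}
\newcommand{\rb}{\overline\rho}\newcommand{\ep}{\epsilon}\newcommand{\cy}{\chi_{\rm cycl}}

\begin{document}
\title{On $\sL$-invariants over quadratic extensions of totally real fields,\\ without ordinarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $F$ be a quadratic extension, of any signature, of a totally real field. Let $\pi$ be a cuspidal representation of parallel weight 2 of an inner form of $\PGL_2$ over $F$ that is Steinberg at a prime above $p\ge7$. We prove that the automorphic $\sL$-invariants of $\pi$ equal the $\sL$-invariant of its Galois representation, whenever the latter is defined and the residual image contains $\SL_2(\bF_p)$. Nothing is assumed at the other primes above $p$.
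\end{abstract}

\tableofcontents

\section{Introduction}

Let $F$ be a number field, $D$ a quaternion algebra over $F$ and $G=D^*/F^*$. Fix a prime $\fp\mid p$ that splits $D$ and a large finite extension $E/\bQ_p$. We study cuspidal representations $\pi$ of $G(\bA_F)$ of parallel weight 2 which are Steinberg at $\fp$. For each sign character $\ep$ and each continuous homomorphism $\psi:F_\fp^*\to E$, the cohomology of $G(F)$ yields an \emph{automorphic $\sL$-invariant} $\sL_\ep(\pi,\psi)$. If $\pi$ has a Galois representation $V_\pi$ that looks at $\fp$ like that of a Tate curve, there is also an \emph{arithmetic} one, $\sL(V_\pi,\psi)$. For totally real $F$, Spie{\ss} \cite{Sp2} proved
\begin{equation}\label{main}
\sL_\ep(\pi,\psi)=\sL(V_\pi,\psi).
\end{equation}
For modular elliptic curves over general $F$, this is the uniformization conjecture of Guitart, Masdeu and \c{S}eng\"un \cite{GMS}.

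The representation $V_\pi$ is also known to exist when $F$ is a quadratic extension of a totally real field $F_0$. Our main result (Theorem \ref{thm}) is that \eqref{main} holds over all these fields, for every $D$, $\ep$ and $\fp$, provided $p\ge7$ and the residual image contains $\SL_2(\bF_p)$. At the other primes above $p$ the representation $\pi$ may be non-ordinary or supercuspidal, and $p$ may ramify. We have not been able to remove the two provisos.

The proof has three steps. Over a totally real field, the vanishing of $\sL_\ep(\pi,\psi)$ gives an infinitesimal deformation of $V_\pi$, to which the method of Greenberg and Stevens \cite{GS} applies. If $F$ has $s\ge1$ complex places, two things go wrong: $G$ has no Shimura variety, and the deformation is obstructed by a cohomology class one degree higher.

First we lift torsion classes for $G$ to Hilbert--Siegel cusp forms modulo $p^n$ over $F_0$ (Theorem \ref{theta}). The idea of obtaining Kudla--Millson series with torsion coefficients from non-ample line bundles on abelian schemes is due to Kallal and Venkatesh; see \cite{Ka}. We prove the version that we need, in which the weight is bounded independently of the tame level.

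Next we kill the obstruction with Taylor--Wiles primes, in the spirit of \cite{CG} and \cite{HT}. This requires an upper bound for the dimension of a patched module. Such bounds usually come from local-global compatibility at every prime above $p$, which we do not have. Instead we lift our forms modulo $p^j$ to a regular weight that does not depend on the auxiliary primes. Their local Galois representations then lie in a fixed finite type substack of the Emerton--Gee stack, and \emph{any} such substack is small enough (Proposition \ref{dim}).

These two steps treat one quaternion algebra, and the primes $\fp$ that are split over $F_0$. In the last step we reduce to that case by comparing Stickelberger elements, following Gehrmann \cite{Ge1}.

\section{Hilbert--Siegel modular forms and theta series with torsion coefficients}\label{s2}

\paragraph{Notation and preliminary remarks}
Let $F_0$ be totally real, with ring of integers $\cO_0$, different $\mathfrak d$ and finite adeles $\bA_0$. Let $F/F_0$ be quadratic with $s\ge1$ complex places, automorphism $\sigma$ and character $\chi_F$. We fix $p\ge7$ and an isomorphism $\bC\cong\Qb$. The field $E$ has valuation ring $\cO$ and uniformizer $\varpi$, and $\cO_n=\cO/p^n$. Absolute Galois groups are denoted by $\fG$, and uniformizers $\varpi_u$ correspond to arithmetic Frobenius elements. We write $q_u$ for the norm of a prime $u$.

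Give ${\rm PGSp}_4/F_0$ the integral structure defined by $\cO_0^2\oplus(\mathfrak d^{-1})^2$. Its Siegel Levi subgroup $M$ consists of the classes $(A,\nu)$ of ${\rm diag}(A,\nu A^{-t})$. We identify $M$ with $\bG_m\times\PGL_2$ by $(A,\nu)\mapsto(y,A)$, where $y=\det A/\nu$. Put $z(a)=(1,a^{-1})\in\bG_m$, and $T[(A,\nu)]=\nu^{-1}A^tTA$ for a symmetric matrix $T$.

We use neat levels $K=\prod K_u$ of the following kind. At the places of a finite set $S$ containing those above $2p$, the group $K_u$ is the image of the elements of $\Sp_4(\cO_u)$ congruent to $\left(\begin{smallmatrix}1&*\\0&1\end{smallmatrix}\right)$ modulo a power of $u$. Elsewhere $K_u$ is hyperspecial, except at the auxiliary primes of \S\ref{s4}. We take $S$ so large that an element of $F_0^*$ with even valuations which is a square at $S$ is a square. Each geometric component of the Shimura variety is then the quotient of a moduli space of polarized abelian $\cO_0$-schemes by the 2-group $\prod_{u\in S}\{\pm1\}$. The polarization is principal on the neutral component.

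Let $X_K$ be a toroidal compactification of the integral model defined by normalization, with boundary $\partial$. For even $k$ put
\[
H^i(K,k,R)=H^i(X_K\otimes R,\omega^k(-\partial)).
\]
We use the following results of Lan \cite[\S\S6--8]{La}, which allow any level and any ramification at $p$. The boundary charts are relative torus embeddings. The groups above are independent of the cone decomposition and carry a prime-to-$p$ Hecke action. Koecher's principle holds. The higher direct images of $\omega^k(-\partial)$ on the minimal compactification vanish, so $H^i(K,k,R)=0$ for $i>0$ if $k$ is large in terms of $K$.

If a classical form $\Phi$ of weight $k$ has Fourier coefficients $a(T,m)$ at $m\in M(\bA_0)$, put
\[
W_\Phi(T,m)=|y(m)|^{-k}a(T,m).
\]
Then $W_\Phi(T,\gamma m)=W_\Phi(T[\gamma],m)$ for $\gamma\in M(F_0)$ with totally positive $\nu$. These coefficients are the $q$-expansions at the cusps of the \emph{Igusa locus}, where the level structure at $p$ is an embedding of a group of multiplicative type. That locus is smooth, and modulo $p$ it is open and closed in the ordinary locus. So $W_\Phi$ is also defined for forms modulo $p^n$. For these we always take $k\equiv2$ modulo $(p-1)p^{n-1}$, so that raising the weight by powers of the Hasse invariant does not change $W_\Phi$.

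We have the \emph{$q$-expansion principle}: if $W_\Phi(\cdot,m)\equiv0$ for one $m$, then the same holds for every $m$ on that component. Indeed, all the cusps concerned lie on one irreducible component of the special fibre of the Igusa locus. To see this, note that each cusp lies on the locus of products of two Hilbert--Blumenthal varieties, whose ordinary part is irreducible with full monodromy \cite[\S4]{DR}. That monodromy and the group $\SL_2(\cO_0)$ at a cusp generate the Galois group of the level structures.

For $u$ outside the level, let $t_u$ be the Hecke operator whose eigenvalue is $q_u^{1/2}$ times the trace of the Satake parameter. In weight 2, or modulo $p^n$, the coefficient $(t_uW)(T,m)$ vanishes unless $T[m]$ is integral at $u$, and then
\begin{equation}\label{hecke}
(t_uW)(T,m)=W(T,mz(\varpi_u))+\sum_AW(T,m(A,\varpi_u))+q_uW(T,mz(\varpi_u)^{-1}).
\end{equation}
Here $A$ runs over the $q_u+1$ cosets of integral matrices of determinant $\varpi_u$.

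Two functions $W$ have the same \emph{germ} at $u$ if they agree whenever $T[m]$ is close enough to 0 at $u$. In characteristic zero, germs form the Siegel Jacquet module. The group $M(F_{0,u})$ acts on germs by translation, and $\bG_m$ acts by $\mu|\cdot|^{3/2-k}$ on a constituent $\mu\otimes\tau$ of the normalized Jacquet module. The element $z(\varpi_u)$ acts as the usual operator $U_u$. Cutting $W_\Phi$ off near $T[m]=0$ is an average over unipotent translations, so the $q$-expansion principle also holds for germs.

\paragraph{Galois representations}
A cuspidal eigenform of weight $k\ge6$ has a representation $r:\fG_{F_0}\to\GL_4(\Qb)$ with $r\cong r^\vee(1)$ and $\tr r(\Frob_u)=t_u$. It is de Rham with Hodge--Tate weights $2-k,0,1,k-1$, and at every finite place it satisfies local-global compatibility up to semisimplification. See \cite{Mo} and \cite[Thm.~2.7.1]{BCGP}. Like the construction of $V_\pi$, this rests on Arthur's classification.

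\begin{lemma}\label{ord}
Let $v\mid p$ and let $\mu\otimes\tau$ be a constituent of the Jacquet module at $v$ of such a form. Suppose that $\delta'=\mu|\cdot|^{3/2-k}$ takes unit values. Then $\delta'\cy^{2-k}$ is a constituent of $r|_{\fG_v}$, and no other constituent of the Jacquet module has character $\mu$.
\end{lemma}
\begin{proof}
The character $\mu|\cdot|^{-1/2}$ occurs in the Weil--Deligne representation. Its slope is that of the extreme Hodge--Tate weight $2-k$, which is simple. By weak admissibility this slope has multiplicity one and defines a Galois constituent. The last assertion follows from this multiplicity one and the geometric lemma.
\end{proof}

\paragraph{Theta series}
Let $(V,b)$ be a quadratic space of dimension 4 over $F_0$ with discriminant field $F$. Assume that it has signature $(3,1)$ at $s$ real places and $(4,0)$ at the others. Its symmetric space $\cD$ is a product of $s$ hyperbolic 3-spaces, whose points we view as tuples $(z_j)$ of negative unit vectors. For $x\in V^2$ let $Q(x)$ be the Gram matrix, and put
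\[
\sigma_x:\cD\to\bR^{2s},\qquad (z_j)\mapsto(b(x_i,z_j))_{i,j}.
\]
If $Q(x)$ is totally positive definite, then $\cD_x=\sigma_x^{-1}(0)$ is an oriented submanifold of dimension $s$.

Let $\Gamma\subset\Spin(V)$ be a torsion-free congruence subgroup, $c\in H^s_c(\Gamma\backslash\cD,R)=H_{2s}(\Gamma,R)$, and $\varphi$ an $R$-valued $\Gamma$-invariant Schwartz function on $V(\bA_0)^2$. For totally positive definite $T$ put
\[
\theta(c,\varphi)(T)=\sum_{x\in\Gamma\backslash V^2,\ Q(x)=T}\varphi(x)\,\langle c,\Gamma_x\backslash\cD_x\rangle,
\]
and put $\theta(c,\varphi)(T)=0$ otherwise. This pairing satisfies the projection formula for change of level and for Hecke operators.

For $R=\bC$ these are the coefficients of the Kudla--Millson theta lift, a cusp form of weight 2 which depends equivariantly on $\varphi$ for the Weil representation \cite{KM}. The argument there applies to several indefinite places: the product of the local Kudla--Millson forms is $\sigma_x^*$ of a Gaussian Thom form. We assume that this lift is not identically zero, as Lemma \ref{lift} will show in our case.

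\begin{theo}\label{theta}
Let $L\subset V$ be a lattice with $b(L,L)\subset\cO_0$ and put $\Lambda=L^2$. There are integers $N_0$, $e$ and $k_0(n,m)$ with the following property. Let $N=p^mN'$ with $N'\in\cO_0$ prime to $p$. Let $\Gamma$ preserve $L$, let $c\in H^s_c(\Gamma\backslash\cD,\cO_n)$, and let $\varphi$ be a $\Gamma$-invariant function on $\Lambda/N\Lambda$. Then in every weight $k\ge k_0(n,m)$ there is a cusp form $\Theta(c,\varphi)$ over $\Zb/p^n$, on the neutral moduli space of level $(N_0N)^2$, with
\[
W_{\Theta(c,\varphi)}(T,(A,1))=p^e\chi_F(\det A)\,\theta(c,\varphi(\cdot A))(T)
\]
for all $A\in\GL_2(\bA_0)$ whose determinant generates a principal ideal. For $A\in\GL_2(\widehat\cO_0)$ we have $A\Theta(c,\varphi)=\chi_F(\det A)\Theta(c,\varphi(\cdot A))$.
\end{theo}

The form lives on the whole integral model, and $k_0$ does not depend on $N'$. If $\varphi$ is even at every place, we extend $\Theta(c,\varphi)$ by zero to a form on ${\rm PGSp}_4$.

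\begin{proof}
\emph{Step 1: evaluation maps.} Put $\Lambda^\sharp=\{x\in V^2:2b(x_i,L)\subset\cO_0\}$. After multiplying $N$ by a fixed integer we may regard $\varphi$ as a function on $\Lambda^\sharp/N$.

Let $(\mathcal A,\lambda)$ be the universal object over an affine base ${\rm Spec}\,R$ and put $B=\mathcal A\otimes_{\cO_0}L$. Let $\cL$ be the pull-back of the Poincar\'e bundle $\cP$ of $B$ along $(1,\lambda\otimes b)$. The group $\Gamma$ acts on $(B,\cL)$, and $\cL$ is nondegenerate of index $2s$. Hence the cohomology of $\cL$ is a locally free module $\cW$ of rank $|\Lambda^\sharp/\Lambda|$ placed in degree $2s$ \cite[\S16]{Mu}. Its equivariant cohomology in that degree is $\cW^\Gamma$.

The level structure gives an equivariant homomorphism $C=\Hom(\Lambda^\sharp/N^2,\bG_m)\to B$. Let $\iota$ be $N$ times this map. By bimultiplicativity $\cP(N\beta,N\beta')=\cP(\beta,N^2\beta')$, so $\iota^*\cL$ is canonically trivial. Restrict to $C$ and apply the functional on $R[\Lambda^\sharp/N^2]$ that sends $[Nx]$ to $\varphi(x)$ and the other basis vectors to 0. This maps $\cW^\Gamma$ to $H^{2s}(\Gamma,R)$. Pairing with $c$ gives a map ${\rm ev}_{c,\varphi}$. It commutes with base change, and so glues over non-affine bases.

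\emph{Step 2: Tate objects.} At a cusp, choose an integral linear form $\ell$ that is positive on the non-zero semi-definite exponents. Let $\cR$ be the ring of $p$-integral series $\sum a_Tq^T$ with finitely many terms in each half-space $\ell(T)\le{\rm const}$. This is a Tate ring with a noetherian ring of definition. Over $\cR$, Mumford's construction \cite[Ch.~III]{FC} identifies the adic space of $B$ with $\Hom(\Lambda^\sharp,\bG_m)/\Lambda$, and it trivializes $\cP$ bimultiplicatively on the tori. Sections of $\cL$ over the torus are entire Laurent series in monomials $\mathbf z^x$, $x\in\Lambda^\sharp$. An element $\lambda\in\Lambda$ acts by
\begin{equation}\label{transl}
q^{Q(x)}\mathbf z^x\mapsto q^{Q(x+\lambda)}\mathbf z^{x+\lambda}.
\end{equation}
At other cusps the same holds with $\Lambda$ replaced by a commensurable lattice. We adjoin roots of the $q^T$ when needed.

Fix a singular cocycle $\omega_0$ generating $H^{2s}(\bR^{2s},\bR^{2s}\setminus0;\bZ)$. Extend $\sigma_x$ to the contractible space $\cD\times\Lambda_\bR$ by $\sigma_x(z,w)=\sigma_{x-w}(z)$. For $\mu\in\Lambda^\sharp/\Lambda$ and a singular simplex $\Sigma$ put
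\[
Z_\mu(\Sigma)=\sum_{x\in\mu+\Lambda}\omega_0(\sigma_x\circ\Sigma)\,q^{Q(x)}\mathbf z^x.
\]
A term is non-zero only if $x-w\perp z$ at some point of $\Sigma$. This forces $\ell(Q(x))\ge c_1|x|^2-c_2$ with $c_1>0$, so the series is entire. The cocycle $Z_\mu$ is equivariant for $\Lambda$ and for the stabilizer of $\mu$ in $\Gamma$. By GAGA it defines an invariant element $s_\mu\in\cW(\cR)$.

To evaluate on $C$ we restrict $Z_0$ to $\cD\times0$. If $Q(x)$ is totally positive definite, then $\sigma_x^*\omega_0$ is the Thom class of $\cD_x$. For any other linearly independent pair $x$, the map $\sigma_x$ has no zero. For a dependent pair it takes values in a proper subspace depending only on the linear relations, so it can be pushed off zero equivariantly. Thus the coefficients of all other exponents are coboundaries, and
\begin{equation}\label{tate}
{\rm ev}_{c,\varphi}(s_0)=\sum_T\theta(c,\varphi)(T)\,q^T .
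\end{equation}

\emph{Step 3: the $s_\mu$ come from global sections.} Work on a large finite \'etale cover $Y$ of the generic fibre over $\Qb$. It is a congruence cover, and it has only constant functions. The group $\Hom(\Lambda^\sharp/\Lambda,\bG_m)$ and the operators \eqref{transl} with $\lambda\in\Lambda^\sharp$ give elements of finite order in the theta group of $\cL$. These extend over $Y$. They decompose $\cW$ into isomorphic line bundles $\cW_\mu\ni s_\mu$, and the translations permute the $s_\mu$.

Grothendieck--Riemann--Roch gives $c_1(\cW)=-\frac12{\rm rk}(\cW)\,c_1(\omega_B)$ rationally. Here the term $c_1(\cL)^{\dim B+1}$ does not contribute, as one sees from $[2]^*\cL=\cL^4$. Since $\omega_B=\omega^4$, the bundle $\cW_0\otimes\omega^2$ is torsion.

Choose $(c,\varphi)$ in characteristic zero with non-zero theta lift $g$. After rescaling, $\varphi$ is supported in $\Lambda$. By \eqref{tate}, the rational section $\mathbf s={\rm ev}_{c,\varphi}^{-1}(g)$ of $\cW_0\otimes\omega^2$ has expansion $s_0$. It is therefore $\Gamma$-invariant and independent of $(c,\varphi)$. The translates of $g$ by rational symmetric matrices are lifts of the same kind, and they have no common zero. So $\mathbf s^{-1}$ is regular. A non-zero section of a torsion bundle on $Y$ vanishes nowhere. Hence $\mathbf s$ and its translates form a basis of $\cW\otimes\omega^2$.

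This argument applies at every cusp. So at any cusp $\mathbf s$ is a combination of the $s_\mu$ with \emph{constant} coefficients. The expansion $s_0$ has integral exponents, so $\mathbf s$ descends to some level $N_0$ of our type. An element $A\in\GL_2(\widehat\cO_0)$ preserves $\cW_0$ and multiplies $\mathbf s$ by a constant, which is $\chi_F(\det A)$ by comparison with $g$.

\emph{Step 4: construction.} Choose $e$ so that $p^e\mathbf s$ is integral on the open integral model of level $N_0$ and has integral coefficients at its finitely many cusps. On the Igusa locus take ${\rm ev}_{c,\varphi}(p^e\mathbf s)$, and on the rest of the ordinary locus take 0.

Write $C=C_p\times C'$. The bundle $\cP$ is canonically trivial on pairs of points of coprime orders. So restriction to $C$ factors through $\mathcal E\otimes\cO(C')$, where $\mathcal E$ is the direct image of $\cL|_{B[p^m]}$. This first map is defined on the whole open model. It is followed by a $\Gamma$-equivariant map $\mathcal E\to\cO(C_p)$, defined over the ordinary locus and independent of $N'$ up to a scalar automorphism of $C_p$. Modulo $p^n$, that map extends equivariantly after multiplication by a power of the Hasse invariant depending only on $n$ and $m$.

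This defines $\Theta(c,\varphi)$, which extends to the compactification by Koecher's principle. The construction is equivariant for $\GL_2(\widehat\cO_0)$. The formula for $W$ follows from \eqref{tate}, because $A\in\GL_2(F_0)$ changes the orientation of $\cD_x$ by the value of $\chi_F$ on the finite idele $\det A$.

\emph{Step 5: cuspidality.} At any zero-dimensional cusp of the Igusa locus, $C_p$ maps into the torus. A point of $\iota(C')$ has the form $\beta q^\alpha$, with $\beta$ a torsion point of the torus and $\alpha\in\Lambda_\bQ$. By bimultiplicativity, our trivialization of $\cL$ there is the analytic one multiplied by $q^{Q(\alpha)}$ and by a root of unity. By Shapiro's lemma we may replace $\Gamma$ by the stabilizer of the point. The restriction of $s_\mu$ is then computed on $\cD\times\{-\alpha\}$. It is a sum of the cocycles $q^{Q(x)}\sigma_x^*\omega_0$, for $x\in\mu+\alpha+\Lambda$, with constant coefficients. As in Step 2, only positive definite exponents survive.

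Every boundary component of the Igusa locus contains such a cusp. So $\Theta(c,\varphi)|_\partial$ vanishes over the ordinary locus and is killed by a power of the Hasse invariant. This power is independent of $N'$: the boundary is flat over the bases of the charts, and these change by \'etale covers when the tame level grows.
\end{proof}

\section{Automorphic and arithmetic $\sL$-invariants}

\paragraph{Automorphic $\sL$-invariants}
Let $D$, $G$, $\fp$ and $\pi$ be as in the introduction, and let $d$ be the number of archimedean places that split $D$. Let $U\subset G(\bA_F^{\fp,\infty})$ be a level, $\mathsf M$ an $\cO[G(F_\fp)]$-module and $R$ an $\cO$-module. Put
\[
\cH^i(\mathsf M,U;R)=H^i\big(G(F)_+,{\rm Maps}(G(\bA_F^{\fp,\infty})/U,\Hom_\cO(\mathsf M,R))\big).
\]
For $R=E/\cO$ we mean the direct limit over the $\cO_n$. We abbreviate $\cH^i(\mathsf M,U;\cO)\otimes E$ to $\cH^i(\mathsf M)$.

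For $\psi:F_\fp^*\to\cO$, let $I(\psi)$ be the continuous induction of the character $1+\varepsilon\psi$ with values in the dual numbers. Let $\widetilde\sE(\psi)$ be the submodule of functions that are constant modulo $\varepsilon$, and let $\sE(\psi)$ be its quotient by the constant multiples of $\varepsilon$. Writing $\St$ for the continuous Steinberg representation, we have exact sequences \cite[\S2]{Sp2}
\begin{equation}\label{seq}
0\to\St\to\sE(\psi)\to\cO\to0,\qquad 0\to\widetilde\sE(\psi)\to I(\psi)\to\St\to0.
\end{equation}
The $(\pi,\ep)$-part of $\cH^{d+i}(\St)$ is a sum of $\binom si$ copies of $(\pi^{\fp,\infty})^U$. For $\psi=v_\fp$, the connecting map $\delta_\psi$ of the first sequence is an isomorphism on $(\pi,\ep)$-parts. See \cite[\S1]{GP} and \cite[\S3]{Ge2}. One defines $\sL_\ep(\pi,\psi)$ by
\[
\delta_\psi=\sL_\ep(\pi,\psi)\,\delta_{v_\fp}\quad\text{on }\cH^d(\St)_{\pi,\ep}.
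\]
It is linear in $\psi$ and independent of $U$. Twisting by a quadratic character that is trivial at $\fp$ only changes $\ep$ \cite[\S2]{Ge1}.

\paragraph{Arithmetic $\sL$-invariants}
Let $F/F_0$ be as in \S\ref{s2}. By \cite[Thm.~2.7.3]{BCGP} there is a two-dimensional representation $V_\pi$ of $\fG_F$ with determinant $\cy$ whose Frobenius traces are the Hecke eigenvalues $a_\fq$ of $\pi$. Let $\rb$ be its reduction. The arithmetic $\sL$-invariant is defined when $V_\pi|_{\fG_\fp}$ is a non-crystalline extension of $E$ by $E(1)$. If $\xi\in H^1(F_\fp,E(1))$ is the class of this extension, the definition is
\[
\psi\cup\xi=\sL(V_\pi,\psi)\;v_\fp\cup\xi .
\]

\begin{theo}\label{thm}
Let $F$ be a quadratic extension of a totally real field with at least one complex place. Assume that $\sL(V_\pi,\cdot)$ is defined, that $p\ge7$, and that the image of $\rb$ contains a conjugate of $\SL_2(\bF_p)$. Then $\sL_\ep(\pi,\psi)=\sL(V_\pi,\psi)$ for all $\psi$ and $\ep$.
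\end{theo}

Suppose that $\pi$ has rational eigenvalues, and take a non-zero integral class in its $\ep$-part. The cup product with the universal extension of $\St$ \cite[\S2]{Sp2} maps the homology in degree $d+1$ to $F_\fp^*$. The image is the automorphic period lattice of \cite{GMS}.

\begin{coro}
Let $F$ be as in Theorem \ref{thm}. Let $\pi$ correspond to an elliptic curve $A/F$ with split multiplicative reduction at $\fp\mid p$, where $p\ge7$. Assume one of the following.

(a) The Galois image on $A[p]$ contains $\SL_2(\bF_p)$.

(b) The prime $p$ is unramified in $F$, and $A$ has good supersingular reduction at some prime above $p$.

\noindent Then the automorphic period lattice is commensurable with the Tate lattice $q_A^\bZ$.
\end{coro}
\begin{proof}
In case (b), the inertia groups provide a non-split Cartan subgroup and an element with eigenvalues $1$ and $a\ne\pm1$. This implies (a) by \cite[\S\S1--2]{Se}. By Theorem \ref{thm}, every period $x$ satisfies $\psi(x)v_\fp(q_A)=\psi(q_A)v_\fp(x)$ for all $\psi$. So $x^{v_\fp(q_A)}q_A^{-v_\fp(x)}$ is a root of unity. Some period has $v_\fp(x)\ne0$, because $\delta_{v_\fp}$ is injective.
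\end{proof}

\begin{remark}
For totally real $F$, the equality \eqref{main} was proved by Spie{\ss} \cite{Sp2} and by Gehrmann and Rosso \cite{GR}. Gehrmann and Pati \cite{GP} treat higher weights under non-criticality assumptions. In the presence of complex places, Gehrmann \cite{Ge1} has results for base change forms under a non-vanishing hypothesis. Barrera Salazar, Graham and Williams \cite{BGW} treat $\GL_n/\bQ$, where cohomology also occurs in several degrees. They assume the non-abelian Leopoldt conjecture, besides residual and tangent space hypotheses. Proposition \ref{dim} below is our substitute for that conjecture.

The full statement would be \eqref{main} for all $p$ and all number fields. We use the residual hypothesis to keep the patched modules finitely generated and to kill a dual Selmer group, and the subfield $F_0$ to produce Galois representations. The existence of $A$, which is part of the conjecture in \cite{GMS}, is not addressed here.
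\end{remark}

\section{Proof of the comparison theorem if $D$ is definite and $\fp$ splits}\label{s4}

In this section $D$ is ramified exactly at the real places of $F$, and $\fp$ divides a split prime $v=\fp\fp'$ of $F_0$. Thus $d=s$ and there is no sign. The algebra $D$ descends to $F_0$. With a suitable multiple of the reduced norm, $V=\{x\in D:x^\sigma=\bar x\}$ is then as in \S\ref{s2}. We have $\Spin(V)=D^1$ and ${\rm GSO}(V)/\bG_m=G$.

After a quadratic twist that is trivial at $\fp$, we may assume:

(T1) $\pi_{\fp'}\not\cong\St$, and $\rb|_{\fG_{\fp'}}$ has no trivial constituent.

(T2) At some prime not dividing $p$, inertia acts trivially on $\rb$ and through $\{\pm1\}$, non-trivially, on $\rb^\sigma$.

\noindent Indeed, (T1) excludes at most three of the at least four characters of $F_{\fp'}^*$ of order dividing 2. Let $F_1$ be the Hilbert class field of $F_0$. It is totally real, so it does not contain $F$. By (T2), the representation $\overline r=\Ind\rb$ is absolutely irreducible on $\fG_{F_1}$.

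\paragraph{The theta lift of $\pi$}
At a split prime $u=\fq\fq'$ we have $V_u^2=F_\fq^2\otimes F_{\fq'}^2\otimes F_{0,u}^2$. The germ at $u$ of a theta series depends only on the restriction of $\varphi_u$ to the cone $Q=0$. This cone consists of the pairs of rank at most one and of two open orbits $\cN_\fq$ and $\cN_{\fq'}$, where
\[
\cN_\fq=\{w\otimes A:\ 0\ne w\in F_\fq^2,\ A\text{ invertible}\}.
\]

Let $U_1(m)\subset\SL_2(\cO_\fp)$ be the stabilizer of the first basis vector $w_1$ modulo $\fp^m$, and let $U'\subset\SL_2(F_{\fp'})$ be a small compact open subgroup. Choose an even $U_1(m)\times U'$-invariant function $\varphi_v^m$ which restricts on the cone to the characteristic function of
\[
\{\pm w\otimes A:\ w\equiv w_1\bmod\fp^m,\ A\in U'\}.
\]
On the cone, these functions are compatible under traces as $m$ varies.

For $0\ne a\in\cO_\fp$, let $U_a$ be the Hecke operator of ${\rm diag}(a,a^{-1})$. The translates that make up its adjoint tile the set $a^{-1}(w_1+\fp^m\cO_\fp^2)$. Hence, with any coefficients,
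\begin{equation}\label{U}
\theta(U_ac,\varphi)\ \text{ and }\ \theta(c,\varphi(\cdot a))\ \text{ have the same germ at $v$, if }\varphi_v=\varphi_v^m.
\end{equation}

A class $\kappa\in\cH^s(\St,U;R)$, evaluated at the Iwahori vector $1_{\cO_\fp}\in\St$, gives a class on an arithmetic quotient of $\cD$. We denote it again by $\kappa$. We always localize at the maximal ideal of $\rb$. This kills the boundary cohomology, which is Eisenstein, so all our classes have compact support.

\begin{lemma}\label{lift}
There are $U$, a class $\kappa\in\cH^s(\St,U;\cO)$ in the $\pi$-part, and $\varphi$ with $\varphi_v=\varphi_v^1$, with the following property. The similitude Kudla--Millson lift $\Phi$ of $(\kappa,\varphi)$ has a non-zero germ at $v$. This germ is fixed by $\bG_m(F_{0,v})$, and the eigenvalues of the $t_u$ on $\Phi$ are the traces of $\Ind V_\pi$.
\end{lemma}
\begin{proof}
Since $\pi\not\cong\pi^\sigma$, any choice of local extensions of $\pi$ to ${\rm GO}(V)$ is automorphic. By \cite[Thm.~1.2]{Ta}, its lift to ${\rm GSp}_4$ is non-zero if all local lifts are non-zero. By the conservation relation \cite{SZ}, some extension has a non-zero lift at each finite place. At the definite places we take the trivial representation and the Gaussian.

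At a place of signature $(3,1)$, the two extensions have lowest ${\rm O}(3)\times{\rm O}(1)$-types $\wedge^2\bC^3\otimes1$ and $\bC^3\otimes{\rm sgn}$. Neither occurs in the joint harmonics for $\SL_2$, so by \cite{SZ} both extensions lift to $\Sp_4$. In the first, the lowest type has minimal degree, and the Kudla--Millson form spans the corresponding joint harmonics. It is therefore a test vector \cite[\S4]{Ho}. So some Kudla--Millson lift of $\pi$ is non-zero. Its Hecke eigenvalues are given by the unramified correspondence.

Now fix the data away from $v$. By \cite[Thm.~8.2]{GT}, the Jacquet module of the local lift at $v$ contains $|\cdot|^{1/2}\otimes\pi_{\fp'}$. In Kudla's filtration \cite{Ku}, the orbit $\cN_\fq$ contributes $\mu\otimes\pi_{\fq'}$, where $\mu$ runs over the exponents of $\pi_\fq$. The pairs of rank at most one contribute only if $\pi_\fq$ and $\pi_{\fq'}$ share an exponent. By (T1), our constituent must come from $\cN_\fp$.

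The even test functions on $\cN_\fp$ are spanned by translates of the $\varphi_v^m$, as $m$ and $U'$ vary. So some $\varphi_v^m$ gives a non-zero germ. By \eqref{U}, this germ depends only on the finite slope part of the vector in $\St^{U_1(m)}$, which is a multiple of the Iwahori vector. Finally, $\bG_m$ acts on the germ by $|\cdot|^{1/2}|\cdot|^{3/2-2}=1$.
\end{proof}

The restriction of $\Phi$ to the neutral component is an integral over ${\rm SO}(V)$. After scaling $\Phi$, it is a finite sum $\sum_i\theta(h_i\kappa,h_i\varphi)$ with $h_i\in{\rm SO}(V)(\bA_0)$ trivial at $v$. From now on $\theta$ and $\Theta$ denote these sums. We may take $\varphi$ integral and even at every place, with all $h_i\varphi$ supported in $\Lambda$.

Fix a Hecke operator $\mathsf h$ for $G$, away from $\fp$, that acts on $\cH^*(\St)$ as a non-zero multiple of the projector onto the line of $\kappa$ in $(\pi^{\fp,\infty})^U$. Its image in degree $s+i$ has dimension $\binom si$. Enlarge $S$ to contain every prime involved so far.

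\begin{lemma}\label{ind}
Let $\bT$ be a local Hecke algebra of classical forms of weight $k\ge6$ with residual representation $\overline r$, and let $r:\fG_{F_0}\to\GL_4(\bT)$ be its Galois representation. Let $\mathfrak I$ be the ideal generated by the traces of the elements of $\fG_{F_1}\setminus\fG_F$.

(a) Modulo $\mathfrak I$, the representation $r$ is induced from a lift $\rho$ of $\rb$ with determinant $\cy$.

(b) For almost all principal primes $u$ that are inert in $F$, the operator $t_u$ kills $W_{\Theta(c,\varphi)}$. These operators generate $\mathfrak I$.
\end{lemma}
\begin{proof}
(a) On $\fG_{F_1}$, the representations $r$ and $r\otimes\chi_F$ have the same trace, so they are isomorphic. The eigenspaces of an intertwiner are the unique $\fG_{FF_1}$-stable summands lifting $\rb$ and $\rb^\sigma$. By uniqueness $\fG_{F_0}$ permutes them, so $r=\Ind\rho$. From $r\cong r^\vee(1)$ we get $\rho\cong\rho^\vee(1)$, and hence $\det\rho=\cy$.

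(b) Let $\varphi_0$ be the characteristic function of $\Lambda_u$. With $A$ as in \eqref{hecke},
\begin{equation}\label{prim}
\varphi^{\rm prim}(x)=\varphi_0(x)-\sum_A\varphi_0(xA/\varpi_u)+q_u\varphi_0(x/\varpi_u)
\end{equation}
is the characteristic function of the $x\in\Lambda_u$ of rank 2 modulo $u$. We have $\chi_F(\varpi_u)=-1$. So by \eqref{hecke} and Theorem \ref{theta}, the expansion of $t_u\Theta$ at $z(\varpi_u)^{-1}$ is the part with $T\equiv0\bmod u$ of $p^e\theta(c,\varphi^u\varphi^{\rm prim})$. This is zero, since $L/u$ has no isotropic plane. Now apply the $q$-expansion principle and Chebotarev's theorem.
\end{proof}

\paragraph{Taylor--Wiles primes}
Put $h=\dim H^1(\fG_{F,S},\ad^0\rb(1))$. For each $n$ there is a set $Q_n$ of $h$ primes $\fq$, lying over distinct split primes $u=\fq\fq'\notin S$, with the following properties:
\begin{itemize}
\item $q_u\equiv1\bmod p^n$;
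\item the eigenvalues $\alpha^{\pm1}$ of $\rb(\Frob_\fq)$ and $\beta^{\pm1}$ of $\rb(\Frob_{\fq'})$ are four distinct elements;
\item $H^1(\fG_{F,S},\ad^0\rb(1))$ injects into $\bigoplus_{\fq\in Q_n}H^1(F_\fq,\ad^0\rb(1))$.
\end{itemize}

This is the argument of \cite[Thm.~2.49]{DDT}, with two additions. First, consider a Sylow 3-subgroup of the image of $\fG_{F(\mu_{p^\infty})}$ under $\rb\oplus\rb^\sigma$. It contains an element that is non-trivial in both factors. Both components then have distinct eigenvalues and non-zero trace, and by (T2) we may change one sign to make the traces different. Second, a non-zero cohomology class stays non-zero when we also adjoin the field cut out by $\rb^\sigma$. This holds because no normal subgroup of the image of $\rb^\sigma$ has a quotient of order $p$.

Let $Q=Q_n$ and let $\Delta\cong(\bZ/p^n)^h$ be the corresponding quotient of $\prod_{\fq\in Q}(\cO_F/\fq)^*$. For $G$, let $U_Q\subset U$ be the kernel of the natural map from the Iwahori level at $Q$ to $\Delta$. For ${\rm PGSp}_4$, let $K_Q\subset K$ be the kernel of the map $y$ from the Siegel parahoric level to $\Delta$. On either side let $e_Q$ be the projector that localizes at the residual Hecke eigenvalues, including the Satake parameters at $Q$, and at $U_\fq=\alpha$ or $U_u=\alpha$.

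Modulo $\varpi$, the Iwahori--Hecke algebra at such a prime is the group algebra of the extended affine Weyl group, whose finite part has order prime to $p$. A module with regular central character is induced from each generalized eigenspace of the translations. Therefore
\begin{equation}\label{tw}
\begin{gathered}
\text{$e_Q$ identifies the localized module at the original level}\\
\text{with the $e_Q$-part at the parahoric level.}
\end{gathered}
\end{equation}
This applies to $\cH^i$, to $H^i(\cdot,k,R)$ and to germs at $v$.

For $\fq\in Q$ replace $\varphi_u$ by the characteristic function of the $x\in\Lambda_u$ with $x\equiv w_1\otimes A\bmod u$, where $\det A$ is a unit with trivial image in $\Delta$. Call the result $\varphi_Q$. A scalar $a\in\cO_u^*$ acts on it as ${\rm diag}(a,a^{-1})\in\SL_2(\cO_\fq)$ does. So $c\mapsto\theta(c,\varphi_Q)$ is $\Delta$-equivariant. Moreover $U_u$ lowers the depth of the level at $u$ to one, so $e_Q\Theta(c,\varphi_Q)$ has level $K_Q$.

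Let $\kappa_Q$ be $e_Q$ applied to the pull-back of $\kappa$. Let $e_v$ be the projector on germs at $v$ onto the part where $\bG_m(F_{0,v})$ acts residually trivially.

\begin{lemma}\label{nonvan}
The germ $f_Q=e_ve_Q\theta(\kappa_Q,\varphi_Q)$ is fixed by $\bG_m(F_{0,v})$ and has the Hecke eigenvalues of $\Ind V_\pi$. Its $p$-adic valuation is finite and independent of $Q$.
\end{lemma}
\begin{proof}
Suppose first that $Q$ is empty. The neutral part of $\Phi$ is a unit multiple of $\sum_\chi\Phi\otimes\chi$, where $\chi$ runs over the characters of the 2-group of components. The projectors retain the $\chi$ with $\chi_v=1$ and $\overline r\otimes\chi\cong\overline r$. By (T1) these are $1$ and $\chi_F$, and $\Phi\otimes\chi_F=\Phi$. So $f_\emptyset$ is a unit multiple of the germ of $\Phi$.

In general we compute in the Jacquet module at each $u$ below $Q$, into which the parahoric invariants inject. On the contribution of $\cN_\fq$, the operator $U_u$ corresponds to $U_\fq$. The orbit $\cN_{\fq'}$ does not contribute to the $\alpha$-part. By the projection formula, we may therefore replace $(\kappa_Q,\varphi_u)$ by $(\kappa,\varphi^{\rm prim})$.

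By \eqref{hecke} and \eqref{prim}, passing from $\varphi_0$ to $\varphi^{\rm prim}$ multiplies the germ at $u$ by
\[
U_u^{-1}\big(2(U_u+q_uU_u^{-1})-t_u\big).
\]
On the $\alpha$-part this is $U_u^{-1}(a_\fq-a_{\fq'})$, a unit. We conclude by \eqref{tw}.
\end{proof}

\paragraph{A bound for the dimension}
Put $S_\infty=\cO[\![\bZ_p^h]\!]$ and choose surjections onto the rings $\cO[\Delta]$. Fix a non-principal ultrafilter. For $S_\infty$-modules $M_n$ with a bounded number of generators, the patched module is the inverse limit, over open ideals $J$, of the ultraproducts of the $M_n/J$.

\begin{prop}\label{dim}
Fix $j$ and $K$, and take $k\ge6$ with $H^i(K,k,\cO)=0$ for $i>0$. Then $e_{Q_n}H^0(K_{Q_n},k,\cO)$ surjects onto $e_{Q_n}H^0(K_{Q_n},k,\cO_j)$ for all $n$. Let $\bT_n$ be its Hecke algebra. The algebras $A_n=\bT_n/(\mathfrak I,p^j)$ patch to a finite $S_\infty$-algebra $A_\infty$ with $\dim A_\infty\le h-s$.
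\end{prop}
\begin{proof}
The $\Delta$-cover of the parahoric level is \'etale along the toroidal boundary as well, since the local monodromy is unipotent and $p$ is prime to $Q$. So the cohomology at level $K_Q$ is a perfect complex over $\cO[\Delta]$. By \eqref{tw} and Nakayama's lemma, its $e_Q$-part is a free module in degree 0, of rank independent of $Q$. This proves the first claim.

At a prime below $Q$, the representation $r$ is a sum of four characters. By local-global compatibility, those lifting $\beta^{\pm1}$ are unramified, and the one lifting $\alpha$ gives the action of $\Delta$. So by Lemma \ref{ind}(a), $A_n$ is a quotient, as an $\cO[\Delta]$-algebra, of the deformation ring of $\rb$ with determinant $\cy$ and ramification in $S\cup Q_n$.

Let $t$ be the number of primes of $F$ above $S$, and frame the deformations at these primes. The dual Selmer group vanishes by the choice of $Q_n$. So by the Greenberg--Wiles formula (as in \cite{CG}), the framed ring is generated over the completed tensor product of the local lifting rings by
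\begin{equation}\label{gen}
h+t-1-[F:\bQ]-s
\end{equation}
elements. In particular $A_n$ has a bounded number of algebra generators. Each is integral of bounded degree over $\cO[\Delta]$, so $A_\infty$ is finite over $S_\infty$.

We claim that at each of these $t$ primes $w$, the restriction $\rho|_{\fG_w}$ factors through a quotient of the local lifting ring with fixed determinant that is independent of $n$ and has dimension at most $3$ if $w\nmid p$, and at most $3+[F_w:\bQ_p]$ if $w\mid p$. For $w\nmid p$ the whole ring modulo $p^j$ has dimension 3 \cite[Thm.~2.5]{Sh}.

For $w\mid p$ we use the stacks $\cX_m$ of rank $m$ \'etale $(\varphi,\Gamma)$-modules for $F_w$. We need the following facts \cite[Prop.~3.6.3, Thms.~4.8.12 and 5.5.12]{EG}.
\begin{itemize}
\item The stack $\cX_m$ is a union of closed algebraic substacks of finite type, and its diagonal is affine of finite presentation.
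\item Its reduced substack has dimension $[F_w:\bQ_p]\,m(m-1)/2$.
\item The lifting rings are versal rings, with $m^2$ framing variables.
\item The potentially semistable locus of given weight and type is closed, and is of finite type modulo $p^j$.
\end{itemize}

The level at $p$ is fixed, so only finitely many inertial types occur in the reduced algebras $\bT_n$. Hence all the $r\bmod p^j$ lie in one finite type substack $\mathcal Z\subset\cX_4$. The points of $\mathcal Z$ together with an involution whose eigenspaces have rank 2 form an algebraic stack of finite type. Its map to $\cX_2$, given by one eigenspace, factors through a closed substack of finite type. Since $r=\rho\oplus\rho^\sigma$ over $A_n$, that substack contains every $\rho|_{\fG_w}$.

Up to nilpotents, the corresponding quotient of the lifting ring is a quotient of the versal ring of $\cX_{2,\rm red}$. The latter has dimension $4+[F_w:\bQ_p]$ and is stable under unramified twists. As $p$ is odd, fixing the determinant lowers the dimension by at least one. This proves the claim.

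The framed version of $A_\infty$ is a power series ring over $A_\infty$ in $4t-1$ variables. By \eqref{gen} and the claim, its dimension is at most
\[
(3t+[F:\bQ])+(h+t-1-[F:\bQ]-s)=(4t-1)+(h-s).\qedhere
\]
\end{proof}

\paragraph{Killing the obstruction}
\begin{prop}\label{kill}
Let $o\in\mathsf h\,\cH^{s+1}(\St,U;\cO)$ and $n\ge1$. For one of the sets $Q$ above, the class $e_Q(p^{-n}o)$ vanishes in $\cH^{s+1}(\St,U_Q;E/\cO)$.
\end{prop}
\begin{proof}
The Pontryagin dual of $e_Q\cH^*(\St,U_Q;E/\cO)$ is the homology of a perfect complex $C_Q$ over $\cO[\Delta]$, as one sees from the resolution of $\St$ given by the tree. By \eqref{tw}, $C_Q\otimes_{\cO[\Delta]}\cO\cong C_\emptyset$. So minimal models patch to a perfect complex $P$ over $S_\infty$, with an endomorphism $\mathsf h$ and with $P\otimes_{S_\infty}\cO\cong C_\emptyset$.

By Theorem \ref{theta}, the assignment $c\mapsto W_{e_Q\Theta(c,\varphi_Q)}$ defines a $\Delta$-equivariant map on $e_Q\cH^s(\St,U_Q;E/\cO)$. Composing it with an $\cO$-linear map to $E/\cO$ gives an element $x_Q\in H_s(C_Q)$. By Lemma \ref{nonvan}, we can arrange that the valuation of $\langle x_Q,\kappa_Q\rangle$ is bounded independently of $Q$. The limit $x\in H_s(P)$ then satisfies $\langle x,\kappa\rangle\ne0$.

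By the Artin--Rees lemma there is $j$ with $p^jH_s(P)\cap S_\infty x\subset pS_\infty x$. The level at $p$ is fixed. So by Theorem \ref{theta}, the forms $e_Q\Theta(c,\varphi_Q)$ modulo $p^j$ can be taken of one large weight $k$ for all $Q$. They lift to characteristic zero by Proposition \ref{dim}, and by Lemma \ref{ind}(b) the Hecke algebra acts on their $q$-expansions through the algebras $A_n$.

Fitting ideals commute with base change. Hence the Fitting ideal of $A_\infty$ over $S_\infty$ kills the image of $x$ in $H_s(P/p^j)\supset H_s(P)/p^j$. It therefore kills $S_\infty x/pS_\infty x$, and
\[
\dim S_\infty x\le h-s+1.
\]

Let $\widehat S$ be the completed localization of $S_\infty$ at its augmentation ideal. It is regular of dimension $h$, with residue field $E$. Split $P\otimes\widehat S=P'\oplus P''$, where $\mathsf h$ is invertible on $P'$ and topologically nilpotent on $P''$. By the choice of $\mathsf h$, a minimal model of $P'$ ends in degrees $s+1$ and $s$ with
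\[
\cdots\to\widehat S^{\,s}\xrightarrow{(g_1,\dots,g_s)}\widehat S\to0 .
\]
The image of $x$ generates $H_s(P')=\widehat S/(g_1,\dots,g_s)$, so this ring has dimension at most $h-s$. Thus the $g_i$ form a regular sequence, and all relations between them have coefficients in the maximal ideal. In other words, $H_{s+1}(P')\to H_{s+1}(P'\otimes E)$ is zero.

The class $o$ vanishes on the homology of $P''\otimes E$. It follows that $o$ vanishes on the image of $H_{s+1}(P)$ in $H_{s+1}(C_\emptyset)$. By Pontryagin duality, $p^{-n}o$ then vanishes on $H_{s+1}(P/J)$ for some open ideal $J$. Finally, $P/J\cong C_Q/J$ for suitable $Q$.
\end{proof}

\paragraph{End of the proof}
Both sides of \eqref{main} are linear in $\psi$ and equal to 1 at $v_\fp$. So it suffices to show that $\sL(\pi,\psi)=0$ implies $\psi\cup\xi=0$.

If $\sL(\pi,\psi)=0$, then a non-zero multiple of $\kappa$ extends to a class $\kappa_1\in\mathsf h\,\cH^s(\widetilde\sE(\psi),U;\cO)$. We call that multiple $\kappa$ again. Let $o\in\cH^{s+1}(\St,U;\cO)$ be the boundary of $\kappa_1$ for the second sequence in \eqref{seq}.

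Fix $n$. By Proposition \ref{kill}, there is $Q$ such that $e_Q(p^{-n}\kappa_1)$ extends to a class in $\cH^s(I(\psi),U_Q;E/\cO)$. Evaluate this class at the standard vector of $I(\psi)$, which is supported on $\cO_\fp$ in the big cell and equal to 1 there. We obtain a class $\tilde c$ of some level $U_1(m)$, with coefficients in $p^{-n'}\cO/\cO$ for some $n'$, such that
\[
U_a\tilde c=\tilde c-2\psi(a)\,p^{-n}\kappa_Q .
\]

Let $\tilde f$ be the germ $e_ve_QW_{\Theta(\tilde c,\varphi_Q)}$, formed with $\varphi_v^m$, and put $f=p^{e-n}f_Q$ modulo $\Zb$. By \eqref{U} and Theorem \ref{theta},
\begin{equation}\label{defo}
z(a)^2\tilde f=\tilde f-2\psi(a)f
\end{equation}
for all $a$ in a subgroup of finite index of $F_\fp^*$.

Lift $\Theta(\tilde c,\varphi_Q)$ to a classical form of large weight $k$. Let $A$ be the finite local ring generated by the Hecke operators and $\bG_m(F_{0,v})$ on the module generated by $\tilde f$. Let $\delta:\fG_\fp\to A^*$ be the character given by $z$. By Lemma \ref{ind}, we have $r=\rho\oplus\rho^\sigma$ on $\fG_F$ over $A$. Since $\cy^{2-k}=1$ in $A$, Lemma \ref{ord} shows that
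\[
\det(\delta(x)-\rho(x))\,\det(\delta(x)-\rho^\sigma(x))=0
\]
for every linear combination $x$ of elements of $\fG_\fp$ with indeterminate coefficients. By (T1), the second factor is residually non-zero if $x$ involves enough elements. It is then not a zero divisor, so the first factor vanishes. Hence
\[
\tr\rho=\delta_1+\delta\quad\text{on }\fG_\fp,\qquad\text{where }\delta_1=\cy\delta^{-1}.
\]

We finish as in \cite{GS}. Fix $g_0\in\fG_\fp$ with $\cy(g_0)\ne1$, and put
\[
P_1=\rho(g_0)-\delta(g_0),\qquad P_2=\delta_1(g_0)-\rho(g_0),\qquad d_0=\delta_1(g_0)-\delta(g_0).
\]
The $P_i$ have determinant zero and sum $d_0$. For $g\in\fG_\fp$ it follows that $P_1\rho(g)P_1=d_0\delta_1(g)P_1$ and $P_2\rho(g)P_2=d_0\delta(g)P_2$. So for any $g_1\in\fG_F$, the function
\[
\mathbf b(g)=d_0\,\delta(g)^{-1}\tr\big(P_1\rho(g)P_2\rho(g_1)\big)
\]
satisfies $\mathbf b(gg')=\mathbf b(g)+\cy(g)\delta(g)^{-2}\mathbf b(g')$.

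On $f$, the function $\mathbf b$ acts through the cocycle $\mathbf b_\pi$ given by the same formula for $V_\pi$ and $\delta=1$. As $V_\pi$ is irreducible, we can fix $g_1$, independently of $n$, so that $\mathbf b_\pi$ represents a non-zero multiple of $\xi$. By \eqref{defo}, on a fixed open subgroup $\fG'\subset\fG_\fp$ we have
\[
\mathbf b(gg')\tilde f=\mathbf b(g)\tilde f+\cy(g)\mathbf b(g')\tilde f+2\psi(g)\cy(g)\mathbf b_\pi(g')f .
\]
So $(\psi\cup\mathbf b_\pi)f=0$ in $H^2(\fG',A\tilde f(1))=A\tilde f$. By Lemma \ref{nonvan}, the order of $f$ tends to infinity with $n$. Hence $\psi\cup\xi$ vanishes on $\fG'$, and therefore on $\fG_\fp$. This proves Theorem \ref{thm} in the case of this section.\qed

\section{Jacquet--Langlands functoriality and base change}

We keep the hypotheses on $p$ and $\rb$. They persist under solvable extensions of $F$, because $\SL_2(\bF_p)$ is perfect.

\begin{theo}\label{jl}
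(a) The invariant $\sL_\ep(\pi,\psi)$ does not depend on $\ep$, and it is unchanged by Jacquet--Langlands transfer.

(b) It is unchanged by base change to a quadratic extension that is split at $\fp$ and lies in a cyclic quartic extension of $F$.
\end{theo}

\begin{proof}[Proof of Theorem \ref{thm} assuming Theorem \ref{jl}]
If $\fp$ is split over $F_0$, use (a) and \S\ref{s4}. Otherwise let $v$ be the prime of $F_0$ below $\fp$. We claim that there is a totally positive $x\in F_0$ such that $F_\fp=F_{0,v}(\sqrt x)$ and $F$ splits the quaternion algebra $(x,-1)$.

Choose a finite place $u\ne v$ that splits in neither $F$ nor $F_0(\sqrt{-1})$. There is $x_0$ such that $(x_0,-1)$ has the required invariant at $v$ and is split outside $\{u,v\}$. Multiplying $x_0$ by a suitable sum of two squares gives $x$.

Now $F(\sqrt x)/F$ satisfies the conditions of (b). The field $F(\sqrt x)$ is quadratic over the totally real field $F_0(\sqrt x)$, and its primes above $\fp$ are split over that field. So we are in the first case.
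\end{proof}

The proof of Theorem \ref{jl} follows \cite{Ge1}. Auxiliary ramification removes the ordinarity hypothesis made there, and twists of order 3 and 4 remove the non-vanishing hypothesis.

\paragraph{Leading terms}
Let $\Pi$ be a set of $t\le2$ primes above $p$ at which $\pi$ is Steinberg. Let $\kappa$ be an integral class in the $(\pi,\ep)$-part of the cohomology with coefficients dual to $\bigotimes_{\Pi}\St$. Let $T\subset G$ be a maximal torus that is split at $\Pi$ and at the archimedean places splitting $D$. If $T$ is split globally, we regard $\kappa$ as a modular symbol and evaluate it at $(0)-(\infty)$. Let $\chi_0$ be a finite order character of $T(\bA_F)/T(F)$ that is trivial at $\Pi$ and whose archimedean part corresponds to $\ep$.

For $\fp\in\Pi$, identify $T(F_\fp)$ with $F_\fp^*$ and $\St$ with functions on $F_\fp$ vanishing at infinity. Pairing $\kappa$ with the fundamental class of $T(F)_+$ gives a measure on $T(\bA_F)/T(F)$. Up to a constant, its value at a character $\chi$ is the toric period of the form with components $\chi_\fp1_{\cO_\fp^*}$ at $\Pi$. For a homomorphism $\chi:T(\bA_F)/T(F)\to\cO_n$, let $\vartheta(\chi)\in\Zb[\cO_n]$ be the integral of $\chi_0\cdot[\chi]$.

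\begin{lemma}\label{lead}
Suppose $\chi_\fp\equiv\psi_\fp\bmod p^n$ for $\fp\in\Pi$. Map $\Zb[\cO_n]$ to $(\Zb/p^n)[X]/X^{t+1}$ by $[a]\mapsto\exp(aX)$. Up to a unit, the image of $\vartheta(\chi)$ is
\[
X^t\,{\rm Per}(\kappa)\prod_{\fp\in\Pi}\sL_\ep(\pi,\psi_\fp),
\]
where ${\rm Per}(\kappa)$ is the $\chi_0$-period of the form with Iwahori vectors at $\Pi$. The equality holds after multiplication by a power of $p$. This power is independent of $n$ and $\chi$, and it also serves for all $\Zb$-linear combinations of translates of $\kappa$.
\end{lemma}
\begin{proof}
We follow \cite{DS}. Put $\zeta=\exp(\chi X)$. Let $\eta^\Pi$ be the fundamental class for the action of $T(F)_+$ on $T(\bA_F^{\Pi,\infty})$, weighted by $\chi_0\zeta$. The weighted fundamental class that defines $\vartheta(\chi)$ is, up to sign, the cap product of $\eta^\Pi$ with the $\zeta$-twisted cocycles $a\mapsto\zeta\cdot(1_{a\cO_\fp}-1_{\cO_\fp})$ for $\fp\in\Pi$.

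In $\St$ we may subtract the coboundary $\zeta(a)1_{a\cO_\fp}-1_{\cO_\fp}$. What remains is congruent modulo $X^2$ to $Xz_{\psi_\fp}(a)$, where
\[
z_\psi(a)=(\psi-\psi(a))1_{a\cO_\fp}-\psi1_{\cO_\fp}.
\]
Up to a factor $\pm2$, the cocycle $z_\psi$ represents the restriction of $\sE(\psi)$ to the torus \cite[\S3.7]{Sp1}. The $\sL$-invariants can be computed with any set $\Pi$ \cite[\S2]{Ge1}. So in the cup product with $\kappa$ we may replace $z_\psi$ by $\sL_\ep(\pi,\psi)z_{v_\fp}$, up to fixed torsion. Finally $z_{v_\fp}(\varpi_\fp)=-1_{\fp\cO_\fp}$, which gives ${\rm Per}(\kappa)$.
\end{proof}

Let $F'/F$ be a quadratic extension split at $\fp$, and let $T$ be $\bG_m$ or $F'^*/F^*$. Let $\Sigma$ be a large finite set of places containing all bad ones.

\begin{lemma}\label{aux}
Given $\psi$, there is $e$ with the following property. For each $n$ there is $\chi$ with $\chi_\fp\equiv p^e\psi\bmod p^n$ that is trivial at the other places of $\Sigma$. Outside $\Sigma$ it is ramified only at primes $\fq$ that split in $F'$ and at which $L(\frac12,\pi_\fq\otimes\chi_{0,\fq}^{\pm1})$ is a $p$-adic unit.
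\end{lemma}
\begin{proof}
We may assume that $\psi$ has values in $\bZ_p$. The $\Sigma$-units of $T$ form a finitely generated subgroup $\mathcal U$ of $F'^*$. By Kummer theory, the image of $\fG_{F'(\mu_{p^\infty})}$ in $\Hom(\mathcal U,\bZ_p(1))$ has finite index. So some $g$ maps to $-p^e\psi|_{\mathcal U}$.

We can multiply $\rb(g)$ by any element of $\SL_2(\bF_p)$ without changing the action of $g$ on solvable extensions. So we may assume that $\tr\rb(g)\ne\chi_0(g)+\chi_0(g)^{-1}$. Choose $\fq$ with Frobenius close to $g$. The $p^n$-th power residue symbol at $\fq$ cancels $p^e\psi$ on $\mathcal U$, and together they define $\chi$.
\end{proof}

At such a prime $\fq$ we replace the spherical vector by the vector with Kirillov function $1_{1+\fq\cO_\fq}$. This is a $\Zb$-linear combination of translates of the spherical vector. For every tame character, its only effect on the period is to remove the Euler factor at $\fq$. In particular the valuation of ${\rm Per}(\kappa)$ does not change.

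\begin{proof}[Proof of Theorem \ref{jl}]
Write $\pi^{\rm spl}$ for the transfer of $\pi$ to $\PGL_2$, $\pi'$ for its base change to $F'$, and $\eta$ for the character of $F'/F$. We use two identities in $\Qb[\cO_n]$, in which $\vartheta'$ is formed with $\pi'$ and the split torus:
\begin{align}
\vartheta_{\chi_0}(\chi)\,\vartheta_{\chi_0\eta}(\chi)&=C\,\vartheta'_{\chi_0\circ{\rm N}}(\chi\circ{\rm N})&&\text{for $\pi^{\rm spl}$ and }T=\bG_m,\label{artin}\\
\vartheta_{\chi_0}(\chi)\,\vartheta_{\chi_0}(-\chi)&=C\,\vartheta'_{\chi_0}(\chi)&&\text{for $\pi$, $T=F'^*/F^*$ and }\chi_0^2=1.\label{wald}
\end{align}
They are checked on the characters of $\cO_n$, by Hecke's integral and by Waldspurger's formula \cite{Wa1}. At $\fp$ and at the auxiliary primes, all tori are split and both sides involve the same zeta integrals. At the other bad places the local data are fixed. So $C$ is independent of $n$.

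Suppose that the central values for $\chi_0$ are non-zero and that the local toric functionals exist. The cohomological and Iwahori vectors have non-zero Mellin transforms, so they are test vectors. We can therefore arrange that $C$ and all the periods ${\rm Per}$ are non-zero. Apply Lemmas \ref{lead} and \ref{aux} and let $n\to\infty$. We find that the product of the two $\sL$-invariants on the left vanishes at $\psi$ if and only if the product of the $\sL$-invariants of $\pi'$ at the two primes above $\fp$ does.

The latter two are equal, by conjugation in ${\rm Gal}(F'/F)$. All these functionals take the value 1 at $v_\fp$. Hence \emph{all the $\sL$-invariants that occur in \eqref{artin}, or in \eqref{wald}, are equal}.

To find non-zero central values we use \cite[Thms.~A and B]{FH}. A cuspidal representation of $\GL_2$ has infinitely many quadratic twists with non-zero central value and prescribed components at finitely many places, in two cases: if it is not self-dual, or if one such twist has root number $+1$.

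(a) Let $\chi_1$ be a cubic character that is trivial at $\fp$. Given two signs, choose distinct quadratic characters $\eta_1,\eta_2$ with these signs, trivial at $\fp$, such that $L(\frac12,\pi^{\rm spl}\otimes\chi_1\eta_i)\ne0$. Then \eqref{artin}, with $\chi_0=\chi_1\eta_1$ and $\eta=\eta_1\eta_2$, shows that $\sL_\ep(\pi^{\rm spl},\psi)$ is independent of $\ep$.

Now let $D$ be a division algebra. At a ramified place $w$, the sign $\eta_w(-1)\varepsilon(\frac12,\pi^{\rm spl}_w\otimes\eta_w)$ takes both values as $\eta_w$ runs over the quadratic characters \cite{Wa2}. Prescribe $\eta_{1,w}$ and $\eta_{2,w}$ so that these signs are opposite. At the other bad places prescribe $\eta_{1,w}=\eta_{2,w}$, trivial at $\fp$ and corresponding to $\ep$ at infinity.

The number of ramified places is even, so the two global root numbers agree. Exchanging the characters at one ramified place changes both. So we can achieve $L(\frac12,\pi^{\rm spl}\otimes\eta_i)\ne0$ for $i=1,2$. Take $\eta=\eta_1\eta_2$. By the Tunnell--Saito criterion, the local functionals for $\eta_1\circ{\rm N}$ exist on $\pi$. Now \eqref{wald} and \eqref{artin} give
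\[
\sL_\ep(\pi,\psi)=\sL(\pi',\psi)=\sL(\pi^{\rm spl},\psi).
\]

(b) Write $\eta=\chi_1^2$. The representation $\pi^{\rm spl}\otimes\chi_1$ is not self-dual, because $\pi$ has a Steinberg component and so is not dihedral. Choose a quadratic character $\eta_1$ such that $\chi_0=\chi_1\eta_1$ is trivial at $\fp$ and $L(\frac12,\pi^{\rm spl}\otimes\chi_0)\ne0$. Since $\chi_0\eta=\chi_0^{-1}$, the functional equation gives $L(\frac12,\pi^{\rm spl}\otimes\chi_0\eta)\ne0$. Apply \eqref{artin}.
\end{proof}

\begin{thebibliography}{BCGP}\small
\bibitem[BGW]{BGW} D. Barrera Salazar, A. Graham, C. Williams, The non-abelian Leopoldt conjecture and equalities of $\mathcal L$-invariants, arXiv:2603.18961.
\bibitem[BCGP]{BCGP} G. Boxer, F. Calegari, T. Gee, V. Pilloni, Abelian surfaces over totally real fields are potentially modular, Publ. Math. IH\'ES 134 (2021).
\bibitem[CG]{CG} F. Calegari, D. Geraghty, Modularity lifting beyond the Taylor--Wiles method, Invent. Math. 211 (2018).
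\bibitem[DDT]{DDT} H. Darmon, F. Diamond, R. Taylor, Fermat's last theorem, Current Developments in Mathematics 1995.
\bibitem[DS]{DS} S. Dasgupta, M. Spie{\ss}, Partial zeta values, Gross's tower of fields conjecture, and Gross--Stark units, J. Eur. Math. Soc. 20 (2018).
\bibitem[DR]{DR} P. Deligne, K. Ribet, Values of abelian $L$-functions at negative integers over totally real fields, Invent. Math. 59 (1980).
\bibitem[EG]{EG} M. Emerton, T. Gee, Moduli stacks of \'etale $(\varphi,\Gamma)$-modules and the existence of crystalline lifts, Ann. of Math. Studies 215 (2023).
\bibitem[FC]{FC} G. Faltings, C.-L. Chai, Degeneration of abelian varieties, Springer, 1990.
\bibitem[FH]{FH} S. Friedberg, J. Hoffstein, Nonvanishing theorems for automorphic $L$-functions on GL(2), Ann. of Math. 142 (1995).
\bibitem[GT]{GT} W. T. Gan, S. Takeda, Theta correspondences for GSp(4), Represent. Theory 15 (2011).
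\bibitem[Ge1]{Ge1} L. Gehrmann, Functoriality of automorphic $L$-invariants and applications, arXiv:1704.00619.
\bibitem[Ge2]{Ge2} L. Gehrmann, Automorphic $L$-invariants for reductive groups, arXiv:1912.05209.
\bibitem[GP]{GP} L. Gehrmann, M. R. Pati, $L$-invariants for cohomological representations of PGL(2) over arbitrary number fields, arXiv:2109.14949.
\bibitem[GR]{GR} L. Gehrmann, G. Rosso, Big principal series, $p$-adic families and $\mathcal L$-invariants, Compos. Math. 158 (2022).
\bibitem[GS]{GS} R. Greenberg, G. Stevens, $p$-adic $L$-functions and $p$-adic periods of modular forms, Invent. Math. 111 (1993).
\bibitem[GM\c{S}]{GMS} X. Guitart, M. Masdeu, M. H. \c{S}eng\"un, Uniformization of modular elliptic curves via $p$-adic periods, arXiv:1501.02936.
\bibitem[HT]{HT} D. Hansen, J. Thorne, On the $\GL_n$-eigenvariety and a conjecture of Venkatesh, Selecta Math. 23 (2017).
\bibitem[Ho]{Ho} R. Howe, Transcending classical invariant theory, J. Amer. Math. Soc. 2 (1989).
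\bibitem[Ka]{Ka} K. Kallal, A Fourier expansion principle for coherent cohomology of powers of Tate curves, arXiv:2610.25772.
\bibitem[Ku]{Ku} S. Kudla, On the local theta-correspondence, Invent. Math. 83 (1986).
\bibitem[KM]{KM} S. Kudla, J. Millson, Intersection numbers of cycles on locally symmetric spaces and Fourier coefficients of holomorphic modular forms in several complex variables, Publ. Math. IH\'ES 71 (1990).
\bibitem[La]{La} K.-W. Lan, Integral models of toroidal compactifications with projective cone decompositions, Int. Math. Res. Not. 2017.
\bibitem[Mo]{Mo} C. P. Mok, Galois representations attached to automorphic forms on $\GL_2$ over CM fields, Compos. Math. 150 (2014).
\bibitem[Mu]{Mu} D. Mumford, Abelian varieties, Oxford University Press, 1970.
\bibitem[Se]{Se} J.-P. Serre, Propri\'et\'es galoisiennes des points d'ordre fini des courbes elliptiques, Invent. Math. 15 (1972).
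\bibitem[Sh]{Sh} J. Shotton, The Breuil--M\'ezard conjecture when $l\ne p$, Duke Math. J. 167 (2018).
\bibitem[Sp1]{Sp1} M. Spie{\ss}, On special zeros of $p$-adic $L$-functions of Hilbert modular forms, Invent. Math. 196 (2014).
\bibitem[Sp2]{Sp2} M. Spie{\ss}, On $\sL$-invariants associated to Hilbert modular forms, arXiv:2005.11892.
\bibitem[SZ]{SZ} B. Sun, C.-B. Zhu, Conservation relations for local theta correspondence, J. Amer. Math. Soc. 28 (2015).
\bibitem[Ta]{Ta} S. Takeda, Some local-global non-vanishing results for theta lifts from orthogonal groups, Trans. Amer. Math. Soc. 361 (2009).
\bibitem[Wa1]{Wa1} J.-L. Waldspurger, Sur les valeurs de certaines fonctions $L$ automorphes en leur centre de sym\'etrie, Compos. Math. 54 (1985).
\bibitem[Wa2]{Wa2} J.-L. Waldspurger, Correspondances de Shimura et quaternions, Forum Math. 3 (1991).
\end{thebibliography}
\end{document}
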